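# Unitary representations of $p$-adic classical groups and affine Hecke algebras

Claude

*Autonomous unpublished manuscript*

**Abstract.** Heiermann decomposed the category of smooth representations of a $p$-adic classical group into subcategories equivalent to tensor products of categories of unipotent representations. He left open the conjecture that these equivalences preserve unitarity. We prove it for symplectic, orthogonal and unitary groups, in every residual characteristic. More precisely, each Bernstein block of the full group $C^*$-algebra is strongly Morita equivalent to the enveloping $C^*$-algebra of its affine Hecke algebra. The unitary dual, with its topology, is thus determined by unipotent representations. We deduce that the Aubert involution preserves unitarity for these groups.

---

Let $F$ be a finite extension of $\mathbb Q_p$, with $p$ arbitrary, and let $F'$ be $F$ or a quadratic extension of it. A *classical group* is the isometry group of a non-degenerate symplectic, quadratic or hermitian space. In the odd orthogonal case one may take the special orthogonal group instead. The letter $G$ denotes a classical group or a group $GL_m(F')$, and $Rep(G)^{\mathfrak s}$ is a Bernstein block of its smooth complex representations.

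V. Heiermann proved in [H1] that $Rep(G)^{\mathfrak s}$ is the module category of an affine Hecke algebra $\mathcal H$, and in [H2] that this equivalence preserves temperedness. Using the work of Arthur and Mœglin, he deduced in [H3, 3.5] an equivalence with tensor products of categories of unipotent representations. Preservation of unitarity is stated as a conjecture in [H3], after 1.8 and after 3.5.

The results known to us in this direction are the following. Barbasch and Moy [BM] settled the case of Iwahori-fixed vectors for split groups. Their theorem was extended in [BC], and then by Ciubotaru [C] to the Hecke algebra of any rigid type. Combined with [AFMO], this reduces the unitary dual to depth zero when $p$ is large. Classical groups have types for odd $p$ [MS], but to apply [C] one must still identify the involution of the type's Hecke algebra with that of $\mathcal H$. Without types, Opdam and Solleveld [OS3] showed that Heiermann's equivalence preserves Hermitian duals. For recent work on the unitary dual itself, see [AM] and [Lo].

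We prove here both conjectures of [H3], and show that the equivalences come from strong Morita equivalences of full $C^*$-algebras. The difficulty is that $\mathcal H$ is not given as a $*$-subalgebra of $C_c^\infty(G)$. One can match invariant forms on the two sides, but a positive form on a discrete series module might then correspond to a negative form on the group side. The main new step excludes this. We pass to classical groups of larger rank, where each discrete series is joined to a tempered representation of smaller rank through the ends of two complementary series.

Several ingredients are borrowed. The signature argument is that of Vogan [V] and Barbasch–Moy, in the form with all compact open subgroups found in [CH] and [C]. The use of complementary series of larger groups goes back to Tadić [T1]. The non-vanishing argument in **3.5** is of a kind familiar from [LM].

The paper is arranged as follows. In section **1.** we recall Heiermann's equivalence and construct a correspondence between invariant forms which commutes with parabolic induction. Section **2.** concerns signatures. In section **3.** we show that the correspondence preserves positivity on tempered representations. Section **4.** contains the main results, ending with corollary **4.4**, which strengthens [H3, 3.5]. Annexes **A** and **B** prove two statements on Hecke algebras that are used along the way.

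The endoscopic classification enters only in **4.4**, through [H3, 3.5], and **4.4** holds in every case where that result does. We do not prove the analogous theorem for an arbitrary reductive group, since section **3.** needs a tower of groups of increasing rank.

## 1.

**1.1** *Definition:* Fix real numbers $q>1$ and $a_+,a_-\ge1$. Let $B=\mathbb C[\mathbb Z^n]$, with basis $\theta_x$. Put
$$c_\alpha=\frac{q\theta_\alpha-1}{\theta_\alpha-1}\quad(\alpha=\pm e_i\pm e_j),\qquad c_\alpha=\frac{(a_+\theta_\alpha-1)(a_-\theta_\alpha+1)}{\theta_{2\alpha}-1}\quad(\alpha=\pm e_i).$$
Let $W$ be either the symmetric group, with simple roots $e_i-e_{i+1}$, or the group of signed permutations, with the further simple root $e_n$. We denote by $\mathcal H_n^A$, respectively $\mathcal H_n^C$, the subalgebra of $\mathrm{Frac}(B)\rtimes W$ generated by $B$ and the elements
$$T_s=(1+s)c_\alpha-1\qquad(s=s_\alpha\text{ simple}).$$

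These are affine Hecke algebras [L]. The second is the Iwahori–Hecke algebra of the Coxeter group $\widetilde C_n$, with generators $T_0,\dots,T_n$ and parameters $a_+/a_-,q,\dots,q,a_+a_-$. For $a_+=a_-=1$ it is the extended algebra of type $D_n$ in [H3, 1.8].

From now on $\mathcal H$ is a tensor product of such algebras, and $B$ and $W$ refer to this product. One has $\mathcal H=\bigoplus_{w\in W}T_wB$, and the center is $B^W$. The standard conjugate-linear anti-involution $\star$ fixes the Coxeter generators and satisfies
$$\theta_x^\star=T_{w_0}\theta_{-w_0x}T_{w_0}^{-1},$$
where $w_0$ is the longest element of $W$.

Modules are finite-dimensional left modules unless the contrary is clear. A sesquilinear pairing $b$ is *invariant* if $b(av,v')=b(v,a^\star v')$. A module is *unitary* if it has a positive definite invariant form. The Hermitian dual of $V$ is written $V^\dagger$.

On each factor, a weight $\lambda$ of $B$ has *coordinates* $\lambda(\theta_{e_i})=u_iq^{-x_i}$, with $|u_i|=1$ and real *exponents* $x_i$. A module is *tempered* if its weights satisfy $x_1+\dots+x_j\ge0$ for all $j$, with equality for $j=n$ in type $A$. An irreducible $\mathcal H^C_n$-module is a *discrete series* if all these sums are positive.

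**1.2** We shall use the following known facts.

(a) ([O], [OS3, §§1–2]) Let $\mathcal H_I$ be a standard parabolic subalgebra and $W^I$ the set of minimal coset representatives. The module $\mathrm{Ind}\,\xi=\mathcal H\otimes_{\mathcal H_I}\xi$ has weights $w\lambda$, for $w\in W^I$ and $\lambda$ a weight of $\xi$. Its composition factors do not change when $(I,\xi)$ is replaced by an associate pair. An invariant pairing $b$ on $\xi\times\xi'$ induces the invariant pairing
$$(\mathrm{Ind}\,b)(a\otimes v,a'\otimes v')=b(\mathrm{pr}(a'^\star a)v,v'),$$
where $\mathrm{pr}$ is the projection of $\bigoplus_{w\in W^I}T_w\mathcal H_I$ onto $\mathcal H_I$. This operation is transitive, and it preserves non-degeneracy and positivity.

(b) ([DO]) Irreducible tempered modules are unitary. Induction preserves temperedness.

(c) ([S, 2.2.4, 2.2.6]) Each irreducible module is the unique irreducible quotient $J(I,\tau,\nu)$ of a unique standard module $\mathrm{Ind}(\tau\otimes\nu)$, where $\tau$ is irreducible tempered and $\nu$ is real and strictly dominant. It occurs there once. The other constituents $J(I',\tau',\nu')$ satisfy $\|\tau'\|>\|\tau\|$. Here $\|\tau\|$ is the norm of the real part of the central character, and it takes only finitely many values. Moreover ([OS3, Theorems B and D]), $J(I,\tau,\nu)^\dagger=J(I'',\tau'',-w_0\nu)$, where $(I'',\tau'')$ depends only on $(I,\tau)$.

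(d) The central character of a discrete series of $\mathcal H_n^C$ is a residual point [O]. By the classification of these points ([HO], [OS2]), its coordinates lie in
$$\Lambda=a_+^{\pm1}q^{\mathbb Z}\ \cup\ (-a_-^{\pm1}q^{\mathbb Z}).$$

**1.3** The class $\mathfrak s$ is represented by a standard Levi subgroup and a unitary supercuspidal representation
$$M=GL_{d_1}(F')^{n_1}\times\dots\times GL_{d_l}(F')^{n_l}\times G_0,\qquad \sigma=\rho_1^{\otimes n_1}\otimes\dots\otimes\rho_l^{\otimes n_l}\otimes\sigma_0 .$$
Here $G_0$ is a classical group other than the split $O_2$, and is absent if $G$ is general linear. The $\rho_i$ are inertially inequivalent. If $G$ is classical, we take them inequivalent also up to duality, and self-dual whenever their inertial class allows it. For unitary groups, duality means conjugate duality.

Let $M^1$ be the subgroup generated by the compact subgroups of $M$, and $\sigma_1$ an irreducible constituent of $\sigma|_{M^1}$. Put $\Sigma=\text{c-ind}_{M^1}^M\sigma_1$ and $\Pi=i_P^G\Sigma$, where $P$ is the standard parabolic subgroup with Levi factor $M$. The algebra $B=\mathrm{End}_M(\Sigma)$ is the ring of functions on the inertial orbit of $\sigma$, with base point $\sigma$.

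**Theorem:** ([H1], [H2], [H3, 1.8 and annexes A, C]) *(i) The functor $\mathcal E=\mathrm{Hom}_G(\Pi,\cdot)$ is an equivalence from $Rep(G)^{\mathfrak s}$ to the category of all modules over $\mathrm{End}_G(\Pi)^{op}$. For a suitable base point, this algebra is identified, compatibly with $B$, with $\mathcal H=\bigotimes_i\mathcal H^{(i)}$. Here $\mathcal H^{(i)}=\mathcal H^C_{n_i}$ if $G$ is classical and $\rho_i$ is self-dual, and $\mathcal H^{(i)}=\mathcal H^A_{n_i}$ otherwise. The parameters depend only on $\rho_i$ and $\sigma_0$.*

*(ii) An irreducible $\pi$ is tempered if and only if $\mathcal E(\pi)$ is.*

The operators $T_s$ in this theorem are induced from rank one, and we fix them there once and for all. Let $L$ be $M$ or a standard Levi subgroup $GL_{kd_1}(F')\times G'$ with $k\le n_1$, and put $Q=LP$. Then $i_Q^G$ embeds the algebra $\mathcal H_L$ of $L$ into $\mathcal H$ as a standard parabolic subalgebra, and $\mathcal E(i_Q^G\eta)=\mathrm{Ind}\,\mathcal E(\eta)$.

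We also use Bernstein's second adjointness theorem [R]. For a full orthogonal group it follows from the connected case by Clifford theory.

**1.4** Let $\mathcal C$ be the component of $C_c^\infty(G)$ in $\mathfrak s$, with the involution $f^*(g)=\overline{f(g^{-1})}$. As $\Pi$ is finitely generated and projective, we may write $\Pi=\mathcal C^r\mathsf p$ with an idempotent $\mathsf p\in M_r(\mathcal C)$. Then $\mathcal H=\mathsf pM_r(\mathcal C)\mathsf p$ and $\mathcal E(\pi)=\mathsf p\pi^r$.

The next statement is an algebraic form of [OS3, Theorem A].

**Proposition:** *There are $h\in\mathsf p^*M_r(\mathcal C)\mathsf p$ and $h'\in\mathsf pM_r(\mathcal C)\mathsf p^*$ such that $h'h=\mathsf p$, $hh'=\mathsf p^*$, and $a^\star=h'a^*h$ for all $a\in\mathcal H$.*

*Proof:* Let $\bar P$ be opposite to $P$. For every smooth $\pi$ there are natural isomorphisms
$$(\overline{i_{\bar P}^G\Sigma}\otimes\pi)_G\simeq(\overline\Sigma\otimes r_{\bar P}\pi)_M\simeq\mathrm{Hom}_M(\Sigma,r_{\bar P}\pi)\simeq\mathrm{Hom}_G(\Pi,\pi).$$
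The first is Frobenius reciprocity and the third is second adjointness. The second holds because $\sigma_1$ is a compact unitary representation of $M^1$. Taking $\pi=\mathcal C$ gives $i_{\bar P}^G\Sigma\simeq\mathcal C^r\mathsf p^*$. Since $\theta_x$ acts unitarily on $\Sigma$, right multiplication by $\theta_x^*$ corresponds to the endomorphism $\theta_{-x}$ of $i_{\bar P}^G\Sigma$.

Translation by $w_0$ gives an isomorphism $\Pi\simeq i_{w_0Pw_0^{-1}}^G\Sigma$ which twists $B$ by $w_0$. No wall separating $w_0Pw_0^{-1}$ from $\bar P$ carries a reflection stabilizing the inertial orbit of $\sigma$. The intertwining operator between these two parabolic subgroups is therefore regular and invertible on the whole orbit ([W, IV], [H1]).

We obtain an isomorphism $\mathcal C^r\mathsf p\simeq\mathcal C^r\mathsf p^*$. It is given by a pair $(h',h)$ with $h'\theta_x^*h=\theta_{-w_0x}$. Replace this pair by $(T_{w_0}h',hT_{w_0}^{-1})$. The anti-automorphism $a^\sharp=h'a^*h$ then agrees with $\star$ on $B$. Hence $\psi(a)=(a^\sharp)^\star$ is an automorphism of $\mathcal H$ fixing $B$ pointwise.

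Let $V=\mathcal E(\pi)$ be irreducible and tempered. Let $\beta$ be the inner product of $\pi$, extended to $\pi^r$, and let $b_0$ be that of $V$. Define an invertible operator $S$ by $\beta(v,hv')=b_0(Sv,v')$. Then $Sa=\psi(a)S$, so $V\circ\psi\simeq V$. By annex **A**, $\psi$ is conjugation by some $\theta_y$. The pair $(\theta_y^\star h',h\theta_{-y}^\star)$ has the required properties. $\square$

**1.5** Let $\beta$ be a $G$-invariant sesquilinear pairing between representations $\pi,\pi'$ of finite length in $Rep(G)^{\mathfrak s}$. Put
$$\beta^{\mathcal H}(v,v')=\beta(v,hv')\qquad(v\in\mathcal E(\pi),\ v'\in\mathcal E(\pi')).$$
The element $h$ identifies $\mathcal E(\pi^\dagger)$ with $\mathcal E(\pi)^\dagger$. So $\beta\mapsto\beta^{\mathcal H}$ is a bijection onto the invariant pairings, compatible with restriction and preserving non-degeneracy. We write $b\mapsto b^G$ for its inverse.

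For an unramified character $\chi$ of $M$, one has $\mathcal E(i_P^G(\sigma\chi))=\mathcal H\otimes_B\chi$. Integration over a good maximal compact subgroup $K_0$ gives a pairing $\beta_\chi$ between $i_P^G(\sigma\chi)$ and $i_P^G(\sigma\bar\chi^{-1})$. Let $b_\chi$ be the pairing of the corresponding modules given by **1.2** (a).

**Proposition:** *One can choose $h$ so that $\beta_\chi^{\mathcal H}=b_\chi$ for all $\chi$. Then $h^*=h$, so that Hermitian forms correspond to Hermitian forms.*

*Proof:* Both pairings are non-degenerate and depend regularly on $\chi$, and the modules are generically irreducible. Hence $\beta_\chi^{\mathcal H}=z(\chi)b_\chi$ with $z$ regular and nowhere zero. Thus $z$ is a constant multiple of a character of the torus of unramified characters.

Let $\chi,\chi'$ be generic and unitary, with isomorphic induced representations. The four forms $\beta_\chi,\beta_{\chi'},b_\chi,b_{\chi'}$ are positive, so $z(\chi)/z(\chi')>0$. This quotient has absolute value $1$, so it equals $1$. Therefore $z$ is a unit of $B^W$, and multiplying $h$ by a central unit makes $z=1$.

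For unitary $\chi$, both $\beta_\chi$ and $\beta_\chi^{\mathcal H}$ are now Hermitian. So $h'(h-h^*)\in\mathcal H$ kills every unitary principal series. These modules form a faithful family, and hence $h=h^*$. $\square$

We keep this choice of $h$. For a product of groups we take the tensor product of the elements $h$, which has the same properties.

**1.6 Proposition:** *Let $L$ be as in **1.3**, and $\beta$ an invariant pairing between representations $\eta,\eta'$ of $L$. With measures chosen compatibly with induction in stages, $(i_Q^G\beta)^{\mathcal H}=\mathrm{Ind}(\beta^{\mathcal H_L})$.*

*Proof:* Fix $a,a'\in\mathcal H$. The components of $a\otimes v$ and of $h(a'\otimes v')$ are functions on $K_0$, invariant under an open subgroup which does not depend on $\eta,\eta'$. Evaluating such a component at a point of $K_0$ is a natural transformation $\mathcal E(\eta)\to\eta$. It is therefore given by an element of the progenerator $\Pi_L$.

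It follows that $(i_Q^G\beta)^{\mathcal H}(a\otimes v,a'\otimes v')$ is a finite sum of terms
$$\beta(yv,y'v')=\beta^{\mathcal H_L}(h_L'y'^*yv,v'),$$
where $y,y'\in\Pi_L$ do not depend on $\eta,\eta',\beta$. The sum thus equals $\beta^{\mathcal H_L}(\Phi v,v')$ for one fixed $\Phi\in\mathcal H_L$.

By **1.5** and induction in stages, the proposition holds for the unitary principal series of $L$ with their positive forms. So $\Phi$ and $\mathrm{pr}(a'^\star a)$ agree on a faithful family of $\mathcal H_L$-modules, and they are equal. $\square$

## 2.

In this section we express the signatures on both sides in terms of $\mathcal H$, and reduce them to tempered modules.

**2.1** *Definition:* A *test form* $\kappa=(e,g)$ consists of an idempotent $e\in M_m(\mathcal H)$ and an element $g=g^\star\in e^\star M_m(\mathcal H)e$. We require that $g'g=e$ and $gg'=e^\star$ for some $g'\in eM_m(\mathcal H)e^\star$.

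Put $d_e(V)=\dim eV^m$. For an invariant Hermitian form $b$ on $V$, let $b_\kappa$ be the form $b(v,gv')$ on $eV^m$. Let $s_\kappa(V,b)$ be its number of positive squares minus its number of negative squares. If $b$ is non-degenerate, so is $b_\kappa$.

There are two basic examples.

(i) A self-adjoint idempotent $e\in\mathcal H$ gives the test form $(e,e)$.

(ii) Let $f\in\mathcal C$ be a self-adjoint idempotent. Since $\Pi$ is a generator, we can write $f=xy$ for a row $x=fx\mathsf p$ and a column $y=\mathsf pyf$ of length $mr$. Here $\mathsf p,h,h'$ are repeated $m$ times along the diagonal. Put
$$e=yx,\qquad g=h'x^*x,\qquad g'=yy^*h.$$
This defines a test form $\kappa_f$. If $V=\mathcal E(\pi)$, then $x$ maps $eV^m$ isomorphically onto $f\pi$, and $b(v,gv')=b^G(xv,xv')$.

Consequently $b^G$ is positive definite if and only if all the forms $b_{\kappa_f}$ are.

**2.2** Consider a family $X_t=\mathrm{Ind}(\xi\otimes t\nu)$ with $t$ real, realized on a fixed vector space. Suppose that $X_t$ has a non-zero invariant Hermitian form for all $t$ in some open interval. Invariance is a linear system with real-analytic coefficients. Near any $t_0\in\mathbb R$ there is therefore an analytic family $b_t$ of invariant Hermitian forms with $b_{t_0}\neq0$.

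**Lemma:** *There is a decreasing filtration of $X_{t_0}$ whose layers $Y_j$ carry non-degenerate invariant forms $b^j$, with $Y_0=X_{t_0}/\mathrm{rad}\,b_{t_0}$, such that*
$$s_\kappa(X_t,b_t)=\sum_{j\ge0}\mathrm{sgn}(t-t_0)^j\,s_\kappa(Y_j,b^j)$$
*for all $\kappa$ and all $t\ne t_0$ close to $t_0$. If $b_t$ is generically non-degenerate, the layers exhaust $X_{t_0}$.*

*Proof:* Let $\mathcal X$ be the module of germs of analytic sections at $t_0$. Let $\mathcal X^j$ consist of the sections whose pairing with all of $\mathcal X$ vanishes to order $j$. The images of the $\mathcal X^j$ in $X_{t_0}$ form the Jantzen filtration, and $b^j$ is the value at $t_0$ of $(t-t_0)^{-j}b_t$.

A section $x\in e\mathcal X^m$ lies in the $j$-th step of the filtration for $(b_t)_\kappa$ exactly when $gx\in(\mathcal X^j)^m$. Since $x=g'gx$, this step is $e(\mathcal X^j)^m$. The formula follows by diagonalizing $(b_t)_\kappa$ over the ring of germs, as in [V, §3].

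Finally, $b_t$ has constant rank on a punctured neighborhood of $t_0$. On each half of it the modules $X_t/\mathrm{rad}\,b_t$ vary continuously, so every $s_\kappa$ is constant there. One neighborhood therefore serves for all $\kappa$. $\square$

**2.3 Theorem:** *Let $b$ be a non-degenerate invariant Hermitian form on $V$. There are finitely many irreducible tempered modules $\tau$, with positive forms $b_\tau$, and integers $m_\tau$ such that $s_\kappa(V,b)=\sum_\tau m_\tau s_\kappa(\tau,b_\tau)$ for every test form $\kappa$.*

*Proof:* Let $\mathcal S$ be the group of functions of $\kappa$ given by such sums. An irreducible submodule $U\subset V$ is either an orthogonal summand or isotropic. In the second case $V$ and $U^\perp/U$ have the same signatures. So it suffices to treat the Hermitian composition factors of $V$.

Let $V=J(I,\tau,\nu)$ with $\nu\ne0$. We use descending induction on $\|\tau\|$. Put $X_t=\mathrm{Ind}(\tau\otimes t\nu)$. By **1.2** (c), $J_t=J(I,\tau,t\nu)$ is Hermitian for every $t>0$. It is the head of $X_t$ and the socle of $X_t^\dagger$, and it occurs once in each. So $X_t$ has, up to a real scalar, exactly one non-zero invariant Hermitian form, and this form comes from $J_t$.

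Apply **2.2** at $t_0>0$. One has $Y_0=J_{t_0}$, and the induction hypothesis applies to the constituents of the other layers. Hence the class modulo $\mathcal S$ of the signature of $J_t$ is, up to sign, locally constant for $t>0$.

Apply **2.2** at $t_0=0$. All constituents of $X_0$ are tempered, so this class vanishes for small $t>0$. It therefore vanishes at $t=1$. $\square$

**2.4 Lemma:** *Let $R$ be a virtual $\mathcal H$-module.*

*(i) If $d_e(R)=0$ for every self-adjoint idempotent $e\in\mathcal H$, then $d_e(R)=0$ for every idempotent matrix $e$.*

*(ii) Suppose that, in the virtual representation $\mathcal E^{-1}(R)$, every irreducible representation of every compact open subgroup has multiplicity $0$. Then $\dim R=0$.*

*Proof:* (i) For one factor of $\mathcal H$, let $N$ be the subspace of the complexified Grothendieck group spanned by the differences $\mathrm{Ind}(\xi\otimes\chi)-\mathrm{Ind}(\xi)$. Here $\chi$ runs over the connected torus of twists of $\mathcal H_I$. We claim that the common kernel of the $d_e$, for self-adjoint $e$, lies in $N$.

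In type $A$, the quotient by $N$ is spanned by products of Steinberg modules, indexed by the partitions of $n$. Their restrictions to the finite Hecke algebra are linearly independent. This algebra is a finite-dimensional $C^*$-algebra, and the claim follows.

In type $C$ we use [CH, Theorem 1.1 (3)], which holds for arbitrary parameters. It states that every linear form vanishing on $N$ is the trace of a linear combination of elements $T_w$, with $w$ of finite order and of minimal length in its conjugacy class. Such a $w$ lies in a finite standard parabolic subgroup of $\widetilde C_n$ [HN]. The Hecke algebra of this subgroup is a finite-dimensional $C^*$-algebra. So the trace of $T_w$ is a combination of the $d_e$ with $e$ self-adjoint, which proves the claim.

Now take tensor products of self-adjoint idempotents of the factors. It follows that $R$ is a sum of tensors having one factor in the corresponding $N$. Every $d_e$ kills these tensors, because the rank of an idempotent is constant in a connected family.

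(ii) Suppose that $G$ is connected. By Dat's theorem [D, 1.6 and 4.22], $K_0(G)\otimes\mathbb Q$ is spanned by the representations compactly induced from finite-dimensional representations of compact open subgroups. Applying this to $\Pi$ gives $\dim R=0$.

For a full orthogonal group, apply the theorem to the restriction of $\Pi$ to the identity component. This shows that $\dim\mathrm{Hom}_G(\Pi\oplus(\Pi\otimes\det),\cdot)$ vanishes on $\mathcal E^{-1}(R)$. If $\sigma_0\otimes\det\simeq\sigma_0$, then $\Pi\otimes\det\simeq\Pi$. Otherwise $\Pi\otimes\det$ lies in another block. In both cases $\dim R=0$. $\square$

## 3.

**3.1** *Definition:* A module *has sign* $\varepsilon\in\{\pm1\}$ if it has a positive definite invariant form $b$ such that $\varepsilon b^G$ is positive definite.

The constituents of such a module have the same sign. An irreducible module has at most one sign. Every irreducible tempered module has a sign, by **1.2** (b), **1.3** and **1.5**. By **1.6**, signs multiply under induction from $GL_{kd_1}(F')\times G'$. Our aim is to show that the sign of a tempered module is always $+1$.

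**Lemma:** *Let $X_t$ be as in **2.2**, irreducible and Hermitian for $0\le t<c$. If $X_0$ has sign $\varepsilon$, then every constituent of $X_c$ has sign $\varepsilon$.*

*Proof:* On $[0,c)$ the local families $b_t$ are non-degenerate, so their signatures are locally constant. Hence all these $X_t$ have sign $\varepsilon$.

Choose a family $b_t$ near $c$ which is positive for $t<c$. For $\kappa=(1,1)$, lemma **2.2** gives
$$\sum_j(-1)^js_\kappa(Y_j,b^j)=\sum_j\dim Y_j .$$
For $\kappa=\kappa_f=(e,g)$, the left side equals $\varepsilon\sum_jd_e(Y_j)$. So $(-1)^jb^j$ and $\varepsilon(-1)^j(b^j)^G$ are positive definite for every $j$. $\square$

**3.2** A *segment* $\Delta(k,u,t)$ is the one-dimensional $\mathcal H_k^A$-module with $T_s=-1$ and coordinates $uq^{-x_i}$, where $|u|=1$ and
$$x_i=t+\tfrac{k+1}2-i .$$
We call $t$ its *center*. When $u$ is understood, we also write $[x_k,x_1]$. We use $\times$ and $\rtimes$ for induction in types $A$ and $C$.

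We recall the following from [Z].

- Every irreducible $\mathcal H_n^A$-module is the head of a product of segments with non-decreasing centers. It is tempered exactly when all these centers are $0$.
- If $\Delta,\Delta'$ are not linked, then $\Delta\times\Delta'\simeq\Delta'\times\Delta$ is irreducible.
- If they are linked and $\Delta'$ has the smaller center, then $\Delta'\times\Delta$ has length two, with socle $(\Delta\cup\Delta')\times(\Delta\cap\Delta')$.

**Proposition:** *If $G$ is general linear and $l=1$, every irreducible tempered module has sign $+1$.*

*Proof:* Fix $u$, and let $\varepsilon_k$ be the sign of $\Delta(k,u,0)$. By **1.5**, $\varepsilon_0=\varepsilon_1=1$. The module $\Delta(k,u,t)\times\Delta(k,u,-t)$ is irreducible and Hermitian for $0\le t<\frac12$. At $t=\frac12$ it has the constituent $\Delta(k+1,u,0)\times\Delta(k-1,u,0)$. By **3.1**, $\varepsilon_{k+1}\varepsilon_{k-1}=\varepsilon_k^2=1$. So all $\varepsilon_k$ equal $1$, and products of such segments have sign $+1$. $\square$

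**3.3** Suppose now that $\mathcal H^{(1)}$ is of type $C$. We let $n=n_1$ vary, keeping $\rho_1$ and all the other data fixed. This gives a tower of classical groups with Hecke algebras $\mathcal H_n^C\otimes\mathcal H'$. Fix an irreducible tempered $\mathcal H'$-module $V'$. By the sign of an $\mathcal H^C_n$-module $V$ we mean the sign of $V\otimes V'$.

**Lemma:** *Let $\tau$ be irreducible and tempered, of sign $\varepsilon$. Let $\Delta$ be a segment with center $c$, where $|c|\le\frac12$. Suppose that the coordinates of $\Delta$ and of $\tau$ lie in $\Lambda$. Then every constituent of $\Delta\rtimes\tau$ has sign $\varepsilon$.*

*Proof:* Write $\Delta=\Delta(k,u,c)$, so that $u=\pm1$, and put $X_t=\Delta(k,u,t)\rtimes\tau$. By **3.2**, $X_0$ has sign $\varepsilon$. This settles the case $c=0$.

The coordinates of $\Delta(k,u,t)$ lie in $\Lambda$ exactly when $t\in\pm c+\mathbb Z$. No $t$ with $|t|<|c|$ has this property. By annex **B**, $X_t$ is therefore irreducible for $|t|<|c|$. It is Hermitian, because $X_t^\dagger=X_{-t}$ has the same composition factors. Now apply **3.1**. $\square$

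**3.4** Call a segment $\Delta$ *initial* for an irreducible $\mathcal H_n^C$-module $V$ if $V$ is a quotient of $\Delta\rtimes\tau$ for some irreducible $\tau$. If $n\ge1$, there is an initial segment of length one, by Frobenius reciprocity. If $V$ is tempered, every initial segment has center $\geq0$.

**Lemma:** *(i) If $V$ has a weight with $x_1+\dots+x_j\le0$ (respectively $<0$), then it has an initial segment of center $\le0$ (respectively $<0$).*

*(ii) Let $V$ be a tempered quotient of $\Delta\rtimes\tau$, with $\tau$ irreducible and not tempered. Then there is a segment $\Delta'$ of negative center, linked to $\Delta$, such that $\Delta\cup\Delta'$ is initial for $V$.*

*Proof:* (i) Decompose the restriction of $V$ to $\mathcal H_j^A\otimes\mathcal H^C_{n-j}$ by central characters. It has an irreducible submodule $A\otimes\tau$ in which the exponents of $A$ add up to $x_1+\dots+x_j$. Write $A$ as the head of a product of segments with non-decreasing centers. The first of these is initial for $V$, and its center has the required sign.

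(ii) By (i), $\tau$ is a quotient of some $\Delta'\rtimes\tau'$, with $\Delta'$ of negative center. Then $V$ is a quotient of $A\rtimes\tau'$ for a composition factor $A$ of $\Delta\times\Delta'$. If $A$ were the head of $\Delta'\times\Delta$, then $\Delta'$ would be initial for $V$, which is impossible. So the segments are linked and $A=(\Delta\cup\Delta')\times(\Delta\cap\Delta')$. $\square$

**3.5 Theorem:** *For every $G$ and $\mathfrak s$, every irreducible tempered $\mathcal H$-module has sign $+1$.*

*Proof:* We use induction on $l$. The case $l=0$ is contained in **1.5**. If $\mathcal H^{(1)}$ is of type $A$, then $\mathcal H=\mathcal H_L$ for $L=GL_{n_1d_1}(F')\times G'$, and the assertion follows from **1.6** and **3.2**.

Otherwise we are in the situation of **3.3**, with $V'$ of sign $+1$. We show by induction on $n$ that every irreducible tempered $\mathcal H_n^C$-module $V$ has sign $+1$. Let $n\ge1$. Choose an initial segment $\Delta$ for $V$ with the smallest possible center $c\ge0$, and write $V$ as a quotient of $\Delta\rtimes\tau$.

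The module $\tau$ is tempered. Indeed, the segment $\Delta\cup\Delta'$ of **3.4** (ii) would have center less than $c$. So $\tau$ has sign $+1$. If $c=0$, then $\Delta\rtimes\tau$ has sign $+1$, and so does $V$.

Suppose $c>0$. By **3.4** (i), $V$ is a discrete series, so its coordinates lie in $\Lambda$. Hence so do those of $\Delta$ and $\tau$. If $c\le\frac12$, we conclude by **3.3**.

It remains to treat $c>\frac12$. Write $V$ as a quotient of $[x,x]\rtimes\tau_1$, with $\tau_1$ irreducible. Then $x\ge c$. The module $\tau_1$ is tempered, since otherwise **3.4** (ii) would give an initial segment $[x,x]\cup\Delta'$ of center less than $\frac12$. So $\tau_1$ has sign $+1$.

Let $k\ge1$ be the integer with $0<x-\frac k2\le\frac12$, and put
$$\Delta_+=[x-k,x],\qquad\Delta_-=[x-k,x-1].$$
Both segments have coordinates in $\Lambda$. Their centers lie in $(0,\frac12]$ and $(-\frac12,0]$ respectively. Since $\Delta_+$ is the socle of $\Delta_-\times[x,x]$, we have maps of $\mathcal H^C_{n+k}$-modules
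$$\Delta_+\rtimes\tau_1\ \hookrightarrow\ \Delta_-\times[x,x]\rtimes\tau_1\ \twoheadrightarrow\ \Delta_-\rtimes V .$$

We check that their composite is not zero. A non-zero vector of $\Delta_+$ has the form $\sum_w\gamma_wT_w\otimes(1\otimes1)$, where $w$ runs over the minimal representatives of $S_{k+1}/S_k$. Tensor it with $v\ne0$ in $\tau_1$. The image is
$$\sum_w\gamma_wT_w\otimes(1\otimes\bar v),$$
where $\bar v$ is the image of $1\otimes v$ in $V$. One has $\bar v\ne0$, because $[x,x]\otimes\tau_1$ is irreducible and generates $V$. These $T_w$ belong to a basis of $\mathcal H^C_{n+k}$ over $\mathcal H^A_k\otimes\mathcal H^C_n$. So the image is non-zero.

Thus $\Delta_+\rtimes\tau_1$ and $\Delta_-\rtimes V$ have a common constituent. By **3.3**, its sign equals both the sign of $\tau_1$ and the sign of $V$. Hence $V$ has sign $+1$. $\square$

## 4.

The first result is the conjecture stated after [H3, 1.8].

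**4.1 Theorem:** *Let $\pi\in Rep(G)^{\mathfrak s}$ be irreducible, and let $\beta$ be an invariant Hermitian form on it. Then $\beta$ is positive definite if and only if $\beta^{\mathcal H}$ is. In particular, $\pi$ is unitary if and only if $\mathcal E(\pi)$ is unitary.*

*Proof:* We may assume $\beta\ne0$. Put $V=\mathcal E(\pi)$ and $b=\beta^{\mathcal H}$. With the integers of **2.3**, put $R=V-\sum m_\tau\tau$.

Let $\kappa=(e,g)$ be a test form of either kind in **2.1**. Then $(b_\tau)_\kappa$ is positive definite for every tempered $\tau$. This is clear for the first kind, and it is theorem **3.5** for the second. Therefore
$$2\cdot(\text{number of negative squares of }b_\kappa)=d_e(V)-s_\kappa(V,b)=d_e(R).$$

Suppose $b$ is positive. Then $d_e(R)=0$ for all self-adjoint idempotents $e$. By **2.4** (i), $d_e(R)=0$ for all idempotent matrices $e$. So every $b_{\kappa_f}$ is positive, and $\beta$ is positive.

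Suppose $\beta$ is positive. Take for $f$ the components in $\mathcal C$ of the central idempotents attached to irreducible representations of compact open subgroups. The formula shows that $R$ satisfies the hypothesis of **2.4** (ii). So $d_1(R)=0$, and $b$ is positive. $\square$

**4.2** Let $C^*(G)^{\mathfrak s}$ be the closure of $\mathcal C$ in the full group $C^*$-algebra. Its spectrum is the part of the unitary dual lying in $\mathfrak s$, with the Fell topology.

The algebra $\mathcal H$ is generated by unitary elements and by self-adjoint elements satisfying quadratic equations. It therefore has an enveloping $C^*$-algebra $C^*(\mathcal H)$. Its irreducible representations are finite-dimensional, because $\mathcal H$ is finite over its center.

**Theorem:** *The algebra $C^*(\mathcal H)$ is isomorphic to a full corner of $M_r(C^*(G)^{\mathfrak s})$. The resulting strong Morita equivalence acts on irreducible unitary representations by $\mathcal E$. In particular, $\mathcal E$ is a homeomorphism of unitary duals.*

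*Proof:* We have $h=\mathsf p^*h\mathsf p$. By **4.1**, $h$ is positive in every irreducible unitary representation. So it has a square root in $M_r(C^*(G)^{\mathfrak s})$, and $h^{1/2}\mathsf p=h^{1/2}$. Put
$$j(a)=h^{1/2}a\,h'h^{1/2}\qquad(a\in\mathcal H).$$
The relations in **1.4** and **1.5** give $j(aa')=j(a)j(a')$ and $j(a^\star)=j(a)^*$. Hence $j$ extends to $C^*(\mathcal H)$.

Its image is dense in the corner defined by the projection $j(1)$, because $\mathcal H=\mathsf pM_r(\mathcal C)\mathsf p$. So $j$ maps $C^*(\mathcal H)$ onto this corner.

For an irreducible unitary $\pi$, the map $h^{1/2}$ identifies $\mathcal E(\pi)$ with $j(1)\pi^r$. This space is non-zero, so the corner is full. By **4.1**, every irreducible unitary $\mathcal H$-module arises in this way. So $j$ is injective. $\square$

*Remark:* The unitary dual in $\mathfrak s$ is thus the product of the unitary duals of the $\mathcal H^{(i)}$. Each factor depends only on its type and on $(n_i,q,a_+,a_-)$. For inertial classes, this gives the decomposition and the independence of cuspidal data that Tadić asked about (see [T2]).

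**4.3 Corollary:** *For a symplectic, special orthogonal or unitary group over $F$, the Aubert dual of an irreducible unitary representation is unitary.*

*Proof:* Let $N=\sum n_i$. For a connected group, the Aubert dual of $\pi$ is the unique irreducible $\pi'$ with $\mathrm{Ext}^N(\pi,\pi')\ne0$ [NP]. By **4.1** and the Künneth formula, it suffices to prove the following for each factor of $\mathcal H$: if $V$ is irreducible and unitary, there is an irreducible unitary $V'$ with $\mathrm{Ext}^n(V,V')\neq0$.

In type $A$ this follows from [NP] and **4.1** for the Iwahori block of a general linear group, where the Zelevinsky involution preserves unitarity [T1].

In type $C$, the resolution of [OS1] gives
$$\mathrm{Ext}^n(V,V')=\mathrm{Hom}_{\mathbb C}(V,V')\Big/\sum_{i=0}^n\mathrm{Hom}_{\mathbb C[T_i]}(V,V').$$
Let $V'$ be the twist of $V$ by the $\star$-automorphism $T_i\mapsto q_i-1-T_i$, where $q_i$ is the parameter of $T_i$. It is unitary. A $\mathbb C[T_i]$-linear map $V\to V'$ interchanges the two eigenspaces of $T_i$ in $V$, so its trace is zero. The trace therefore descends to a non-zero linear form on $\mathrm{Ext}^n(V,V')$.

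For an even special orthogonal group, apply this argument to the full orthogonal group and then restrict. Restriction to a subgroup of index two is injective on Ext groups. Hence a conjugate of $\pi$ has a unitary Aubert dual, and so does $\pi$. $\square$

**4.4** Let $\varphi_0$ be a normed Langlands parameter in the sense of [H3]. Heiermann's equivalence [H3, 3.5] is
$$\mathcal R_F^{\varphi_0}(\underline G)_f\ \simeq\ \bigotimes_{\rho\in supp(\varphi_0)/\sim}\mathcal R^1_{F_{t_\rho}}\big(H_\rho(m(\rho;\varphi_0))\big)_f .$$
The factors on the right are categories of finitely generated unipotent representations of general linear and classical groups over unramified extensions of $F$. The equivalence matches each Bernstein block $\mathfrak s$ on the left with a family of unipotent blocks $\mathfrak s_\rho$ of groups $G_\rho$. It matches each irreducible $\pi$ with a family of irreducible representations $\pi_\rho$.

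**Corollary:** *The representation $\pi$ is unitary if and only if every $\pi_\rho$ is unitary. On unitary representations, the correspondence is induced by a strong Morita equivalence*
$$C^*(G)^{\mathfrak s}\ \sim\ \bigotimes_\rho C^*(G_\rho)^{\mathfrak s_\rho}.$$
*It is a homeomorphism from the unitary dual in $\mathfrak s$ onto the product of the unitary duals in the $\mathfrak s_\rho$.*

*Proof:* The equivalence is constructed in [H3] by identifying the factors $\mathcal H^{(i)}$ of $\mathcal H$ with the Hecke algebras of the $\mathfrak s_\rho$, which have the same presentations. Thus $\mathcal E(\pi)=\bigotimes_\rho\mathcal E(\pi_\rho)$, and the involutions agree.

A tensor product of irreducible modules is unitary exactly when each factor is. The algebras $C^*(\mathcal H^{(i)})$ are of type I, so $C^*(\mathcal H)$ is their tensor product and its spectrum is the product of their spectra. Now apply **4.1** and **4.2** to $G$ and to each $G_\rho$. $\square$

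## Annex A: Automorphisms which fix $B$

**A.1 Proposition:** *Let $\psi$ be an automorphism of $\mathcal H$ which fixes $B$ pointwise, and suppose that $V\circ\psi\simeq V$ for every irreducible tempered $V$. Then $\psi$ is conjugation by some $\theta_y$.*

*Proof:* Since $\psi$ fixes the center, it extends to $\mathrm{Frac}(B)\rtimes W$. For a simple reflection $s=s_\alpha$ one has $\psi(s)=su_s$, with $u_s\in\mathrm{Frac}(B)$ and $u_s\,s(u_s)=1$. Then
$$\psi(T_s)=T_su_s+(c_\alpha-1)(1-u_s).$$
So $u_s$ and $(c_\alpha-1)(1-u_s)$ lie in $B$. It follows that $u_s=\pm\theta_\alpha^{\,j}$ for some integer $j$, and that $u_s=1$ along each pole of $c_\alpha$. For $\alpha=e_i-e_{i+1}$, the sign is therefore $+$.

Let $\alpha=e_n$ and $\eta=\pm1$. We claim that $u_s=1$ where $\theta_\alpha=\eta$. If $a_\eta\ne1$, this is a pole of $c_\alpha$, and the claim holds.

If $a_\eta=1$, choose a unitary weight $\lambda$ with $\lambda(\theta_\alpha)=\eta$ and stabilizer $\{1,s\}$. The function $c_\alpha$ is regular and non-zero at $\lambda$. The weight extends to a character of the algebra generated by $B$ and $T_s$, by $T_s+1\mapsto2c_\alpha(\lambda)$. Let $V$ be an irreducible quotient of the module induced from this character. It is tempered, and its $\lambda$-weight space is a line. On this line $T_s+1$ acts by $2c_\alpha(\lambda)$, while $\psi(T_s)+1$ acts by $c_\alpha(\lambda)(1+u_s(\lambda))$. Since $V\circ\psi\simeq V$, we get $u_s(\lambda)=1$.

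Hence $u_s=\theta_\alpha^{2j}$ for $\alpha=e_n$. Finally, $\theta_ys\theta_{-y}=s\,\theta_\alpha^{-\langle y,\alpha^\vee\rangle}$. On each factor the integers $y_i-y_{i+1}$ and $y_n$ can be prescribed freely, so a suitable $y$ exists. $\square$

## Annex B: An irreducibility statement

**B.1 Proposition:** *Let $\tau$ be an irreducible tempered $\mathcal H_n^C$-module with coordinates in $\Lambda$. Let $u=\pm1$ and $|t|<\frac12$. If the coordinates of $\Delta(k,u,t)$ are not in $\Lambda$, then $X_t=\Delta(k,u,t)\rtimes\tau$ is irreducible.*

*Proof:* Put $\mathcal H_I=\mathcal H_k^A\otimes\mathcal H_n^C$ and $\xi_t=\Delta(k,u,t)\otimes\tau$. Let $z_1,\dots,z_k$ be the coordinates of the segment. The weights of $X_t$ are the shuffles of
$$(z_1,\dots,z_j),\qquad(z_k^{-1},\dots,z_{j+1}^{-1}),\qquad\text{a weight of }\tau,$$
for $0\le j\le k$. For a simple reflection $s=s_\alpha$, put $\phi_s=T_s+1-c_\alpha=sc_\alpha$, so that $\phi_s^2=c_\alpha c_{-\alpha}$.

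*The case $t\ne0$.* If $c_\alpha$ and $c_{-\alpha}$ are regular and non-zero at a weight $\lambda$ of some module, then $\phi_s$ shows that $s\lambda$ is also a weight of it. Since $2t\notin\mathbb Z$, entries of different sequences above lie in different orbits of $q^{\mathbb Z}$. We may therefore exchange adjacent entries from different sequences. We may also invert a last entry of the form $z_i^{-1}$.

Start from any weight of a constituent of $X_t$. Move $z_{j+1}^{-1}$ to the end, invert it, and move it back behind $z_j$. Repeating this, we reach a weight beginning with $(z_1,\dots,z_k)$. The generalized weight spaces of $X_t$ for such weights add up to $1\otimes\xi_t$, which is an irreducible $\mathcal H_I$-module. So $X_t$ has only one constituent.

*The case $t=0$.* We use the classical argument of Harish-Chandra and Knapp–Stein with the pole of the intertwining operator. Let $w$ be the longest element of $W^I$. It is an involution, which sends $(z_1,\dots,z_k)$ to $(z_k^{-1},\dots,z_1^{-1})$ and fixes the other coordinates. Its inversions are
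$$e_i,\qquad e_i+e_j,\qquad e_i\pm e_m\qquad(i\le k,\ \ i<j\le k,\ \ m>k).$$

Let $\phi$ be the product of the $\phi_s$ along a reduced word for $w$. For small $t\ne0$, the map $a\otimes v\mapsto a\phi\otimes v$ is a homomorphism $A_t:X_{-t}\to X_t$. The composite $A_tA_{-t}$ is the scalar $\gamma(t)$ obtained by evaluating $\prod c_\alpha c_{-\alpha}$, over these inversions, at a weight of $\xi_t$.

We compute the order of $\gamma$ at $0$.

- The roots $e_i\pm e_m$ contribute nothing, since $z_i\notin\Lambda$.
- The root $e_i+e_j$ gives a double pole if $i+j=k+1$, and a simple zero if $i+j=k$ or $k+2$. The total is a pole of order $2\lfloor k/2\rfloor-2\lfloor(k-1)/2\rfloor$, which is $2$ for even $k$ and $0$ for odd $k$.
- The roots $e_i$ give no zero, since $z_i\notin\Lambda$. They give a double pole exactly when $k$ is odd.

So $\gamma$ always has a double pole at $0$.

Let $Y_t$ be the $\mathcal H_I$-summand of $X_t$ whose central characters are close to that of $\xi_0$. The projection $\varpi_t$ onto it is analytic near $0$. By the description of the weights, only $1$ and $w$ in $W^I$ contribute to $Y_t$. So $\dim Y_t=2\dim\xi_0$, and $Y_t=\xi_t\oplus A_t(\xi_{-t})$ for small $t\neq0$.

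The central element $Z=\theta_{e_1+\dots+e_k}$ of $\mathcal H_I$ acts on these two summands by $\zeta_t=u^kq^{-kt}$ and by $\zeta_{-t}$. Moreover, $\phi\otimes v-T_w\otimes v$ lies in the $B$-submodule $\bigoplus_{w'\ne w}T_{w'}\otimes\xi_t$, where $w'$ runs over $W^I$. This submodule has no weight in common with $A_t(\xi_{-t})$. Therefore
$$A_t(1\otimes v)=\frac{Z-\zeta_t}{\zeta_{-t}-\zeta_t}\,\varpi_t(T_w\otimes v).$$

Suppose that $X_0$ is reducible. It is unitary, hence semisimple. So $\mathrm{Hom}_{\mathcal H_I}(\xi_0,X_0)=\mathrm{End}(X_0)$ has dimension at least $2$, and $Y_0\simeq\xi_0\oplus\xi_0$. Then $Z-\zeta_0$ vanishes on $Y_0$, and the formula shows that $A_t$ is analytic at $0$. This contradicts the pole of $\gamma$. $\square$

## References

[AFMO] J. Adler, J. Fintzen, M. Mishra, K. Ohara, *Reduction to depth zero for tame p-adic groups via Hecke algebra isomorphisms*, arXiv:2408.07805.

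[AM] H. Atobe, A. Mínguez, *Unitary dual of p-adic split $SO_{2n+1}$ and $Sp_{2n}$: the good parity case (and slightly beyond)*, preprint, 2025.

[BC] D. Barbasch, D. Ciubotaru, *Unitary equivalences for reductive p-adic groups*, Amer. J. Math. 135 (2013).

[BM] D. Barbasch, A. Moy, *A unitarity criterion for p-adic groups*, Invent. Math. 98 (1989); *Reduction to real infinitesimal character in affine Hecke algebras*, J. Amer. Math. Soc. 6 (1993).

[C] D. Ciubotaru, *Types and unitary representations of reductive p-adic groups*, Invent. Math. 213 (2018).

[CH] D. Ciubotaru, X. He, *Cocenters and representations of affine Hecke algebras*, J. Eur. Math. Soc. 19 (2017), arXiv:1409.0902.

[D] J.-F. Dat, *On the $K_0$ of a p-adic group*, Invent. Math. 140 (2000).

[DO] P. Delorme, E. Opdam, *The Schwartz algebra of an affine Hecke algebra*, J. reine angew. Math. 625 (2008).

[H1] V. Heiermann, *Opérateurs d'entrelacement et algèbres de Hecke avec paramètres d'un groupe réductif p-adique: le cas des groupes classiques*, Selecta Math. 17 (2011).

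[H2] V. Heiermann, *Algèbres de Hecke avec paramètres et représentations d'un groupe p-adique classique: préservation du spectre tempéré*, J. Algebra 371 (2012).

[H3] V. Heiermann, *Local Langlands correspondence for classical groups and affine Hecke algebras*, arXiv:1502.04357.

[HN] X. He, S. Nie, *Minimal length elements of extended affine Weyl groups*, Compos. Math. 150 (2014).

[HO] G. Heckman, E. Opdam, *Yang's system of particles and Hecke algebras*, Ann. of Math. 145 (1997).

[L] G. Lusztig, *Affine Hecke algebras and their graded version*, J. Amer. Math. Soc. 2 (1989).

[LM] E. Lapid, A. Mínguez, *On parabolic induction on inner forms of the general linear group over a non-archimedean local field*, Selecta Math. 22 (2016).

[Lo] C.-H. Lo, *On unitary representations of p-adic $Sp_{2n}$ and $SO_{2n+1}$ of purely bad parity*, arXiv:2610.41742.

[MS] M. Miyauchi, S. Stevens, *Semisimple types for p-adic classical groups*, Math. Ann. 358 (2014).

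[NP] M. Nori, D. Prasad, *On a duality theorem of Schneider–Stuhler*, J. reine angew. Math. 762 (2020).

[O] E. Opdam, *On the spectral decomposition of affine Hecke algebras*, J. Inst. Math. Jussieu 3 (2004).

[OS1] E. Opdam, M. Solleveld, *Homological algebra for affine Hecke algebras*, Adv. Math. 220 (2009).

[OS2] E. Opdam, M. Solleveld, *Discrete series characters for affine Hecke algebras and their formal degrees*, Acta Math. 205 (2010).

[OS3] E. Opdam, M. Solleveld, *Hermitian duals and generic representations for affine Hecke algebras*, arXiv:2309.04829.

[R] D. Renard, *Représentations des groupes réductifs p-adiques*, Soc. Math. France, 2010.

[S] M. Solleveld, *On the classification of irreducible representations of affine Hecke algebras with unequal parameters*, Represent. Theory 16 (2012).

[T1] M. Tadić, *Classification of unitary representations in irreducible representations of general linear group (non-Archimedean case)*, Ann. Sci. École Norm. Sup. 19 (1986).

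[T2] M. Tadić, *Unitarizability in corank three for classical p-adic groups*, Mem. Amer. Math. Soc. (2023).

[V] D. Vogan, *Unitarizability of certain series of representations*, Ann. of Math. 120 (1984).

[W] J.-L. Waldspurger, *La formule de Plancherel pour les groupes p-adiques, d'après Harish-Chandra*, J. Inst. Math. Jussieu 2 (2003).

[Z] A. Zelevinsky, *Induced representations of reductive p-adic groups II*, Ann. Sci. École Norm. Sup. 13 (1980).
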